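\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\rad}{_{\mathrm{rad}}}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\epsilon}
\newcommand{\fy}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Radiation and singularities at arbitrary energy]{Radiation and singularities at arbitrary energy\\ for the radial energy-critical Schr\"odinger equation}
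\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study radial solutions of the focusing quintic Schr\"odinger equation in three dimensions, with no restriction on the energy and no a priori bound on the kinetic energy. Every global solution, and every type II blow-up solution, is the sum of a free wave and a core located inside the parabolic scale. The core either vanishes or carries at least the energy of the ground state. For most times it is close, in the energy norm, to a sum of boundedly many dilates of elements of a compact set. For every blow-up solution of finite mass, we show that the singular set away from the origin is a discrete family of spheres, each of which absorbs at least the one-dimensional ground state mass per unit area. The solution converges in $L^2$ off the singular set, and blow-up which concentrates mass is always stable. The main tool for blow-up is a Morawetz inequality which holds for the focusing equation with large data. It improves the virial bound on the blow-up rate by a power.
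\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The subject of this paper is the focusing energy-critical equation
\begin{equation}\label{NLS}
 i\p_tu+\Delta u+|u|^4u=0,\qquad u(0)=u_0\in\dot H^1\rad(\R^3).
\end{equation}
All solutions are radial. By \cite{CW}, there is a unique strong solution, continuous in $\dot H^1$ and locally in $L^{10}_{t,x}$, on a maximal forward interval $[0,T_+)$. It conserves the energy and, if $u_0\in L^2$, the mass:
\[
 E(u):=\frac12\|\na u\|_{L^2}^2-\frac16\|u\|_{L^6}^6,\qquad M(u):=\|u\|_{L^2}^2 .
\]
A \emph{free wave} is a function $u_L(t)=e^{it\Delta}u_+$ with $u_+\in\dot H^1\rad$. We say that $u$ \emph{scatters} if $T_+=\infty$ and $u-u_L\to0$ in $\dot H^1$ for some free wave. Finite time blow-up with bounded $\dot H^1$ norm is said to be of \emph{type II}. The ground state $W(x):=(1+|x|^2/3)^{-1/2}$ is a stationary solution, and $\|\na W\|_{L^2}^2=3E(W)$.

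The solutions were classified by Kenig and Merle \cite{KM} for $E(u)<E(W)$, and by Duyckaerts and Merle \cite{DM} for $E(u)=E(W)$. The finite mass assumption in their blow-up statements was recently removed in \cite{MMYZZ}; for non-radial scattering see \cite{CH,SZ}. Nakanishi and Roy \cite{NR} treated $E(u)<E(W)+\ep^2$. In that range, a solution of finite mass scatters, blows up, or remains near the family of ground states. At higher energies there are sufficient conditions for scattering and for blow-up \cite{DR}. Several kinds of special solutions are also known:
\begin{itemize}
\item global solutions containing a ground state whose scale tends to $0$ or to $\infty$ \cite{OP};
\item type II blow-up solutions \cite{Sch,Kim};
\item solutions which blow up on a sphere at the log-log rate \cite{RS,HR}.
\end{itemize}
The soliton resolution conjecture predicts that every global or type II solution splits into a free wave and rescaled ground states. Its analogue for the radial wave equation is a theorem of Duyckaerts, Kenig and Merle \cite{DKM}.

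We describe the solutions of \eqref{NLS} without any condition on their size. Put $I_t:=(0,t)$ if $T_+=\infty$, and $I_t:=(t,T_+)$ if $T_+<\infty$. For $\cK\subset\dot H^1\rad$ and $J\in\mathbb N$, let
\[
 \cK_J:=\Big\{\sum_{n=1}^J\la_n^{-1/2}\fy_n(x/\la_n)\Bigm| \fy_n\in\cK,\ \la_n>0\Big\}.
\]

\begin{thm}\label{Thm:Main}
Let $u$ solve \eqref{NLS}. Assume either that $T_+=\infty$, or that
\begin{equation}\label{typeII}
 T_+<\infty\quad\text{and}\quad\int_t^{T_+}\|\na u(s)\|_{L^2}^2\,ds=O(T_+-t).
\end{equation}
Then there is a free wave $u_L$ such that the core $v:=u-u_L$ and the number $E_c:=E(u)-\lim_{t\to T_+}E(u_L(t))$ have the following properties as $t\to T_+$.
\begin{enumerate}
\item For every $\ep>0$, $\|\na v(t)\|_{L^2(|x|>\ep|I_t|^{1/2})}\to0$.
\item $|I_t|^{-1}\int_{I_t}\|\na v(s)\|_{L^2}^2\,ds\to3E_c$. Either $u$ scatters and $E_c=0$, or $E_c\ge E(W)$.
\item For every $\ep>0$ there are $J\in\mathbb N$ and a compact set $\cK\subset\dot H^1\rad$ such that
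\[
 \limsup_{t\to T_+}\frac{|\{s\in I_t\mid\dist_{\dot H^1}(v(s),\cK_J)>\ep\}|}{|I_t|}\le\ep .
\]
If $T_+=\infty$, then $J$ and $\cK$ depend only on $\ep$ and on an upper bound for $E(u)$.
\end{enumerate}
\end{thm}

Condition \eqref{typeII} holds for type II blow-up, so the theorem applies in particular to all the trapped solutions of \cite{NR}. For global solutions nothing is assumed: a priori the $\dot H^1$ norm may be unbounded. Decompositions into a free wave and a localized or compact part go back to Tao \cite{T04,T07}; see also Liu and Soffer \cite{LS}. Those works assume a uniform $H^1$ bound, and Tao's compactness theorem concerns energy-subcritical equations in dimension at least five. Note that the error in (3) is small in the energy norm, not only in a Strichartz norm.

Our second result covers every blow-up solution of finite mass. Call $x\in\R^3$ \emph{regular} if $u\in L^4((0,T_+);L^\infty(U))$ for some neighborhood $U$ of $x$, and let $\Sigma$ be the set of the other points. Let $Q(y):=3^{1/4}\cosh^{-1/2}(2y)$ be the ground state of the quintic equation on the line, so that $\|Q\|_{L^2(\R)}^2=\sqrt3\,\pi/2$.

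\begin{thm}\label{Thm:Blow}
Let $u_0\in H^1\rad$ and $M:=M(u_0)$, and suppose that $T:=T_+<\infty$.
\begin{enumerate}
\item With an absolute constant $C$, for $t$ close to $T$,
\begin{align*}
 \int_t^T(T-s)\|\na u(s)\|_{L^2}^2\,ds&\le CM^{7/4}(T-t)^{1/4},\\
 \int_t^T\|\na u(s)\|_{L^2}\,ds&\le CM^{7/8}(T-t)^{1/8}.
\end{align*}
\item $\Sigma$ is compact and non-empty. The set $\Sigma\setminus\{0\}$ is the union of a (possibly empty) family of spheres $\{|x|=r_n\}$, whose radii can accumulate only at $0$. There is $u^*\in L^2$ such that $u(t)\to u^*$ in $L^2$ outside every neighborhood of $\Sigma$, and
\[
 |u(t)|^2dx\rightharpoonup|u^*|^2dx+m_0\delta_0+\sum_{n\ge1} m_n\,dS_n,\qquad m_0\ge0,\quad m_n\ge\|Q\|_{L^2(\R)}^2,
\]
where $dS_n$ is the surface measure on $\{|x|=r_n\}$.
\item If $\int_0^T\|\na u\|_{L^2}^2dt<\infty$, then $\Sigma=\{0\}$ and $u(t)\to u^*$ in $L^2(\R^3)$. Otherwise the blow-up is stable: $T_+$ is finite on a neighborhood of $u_0$ in $H^1\rad$ and continuous at $u_0$.
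\end{enumerate}
\end{thm}

Part (2) is the counterpart for \eqref{NLS} of the description which Merle and Rapha\"el \cite{MR05} conjectured for the mass-critical equation; see \cite{MD} for recent work in that setting. By (3), every blow-up on a sphere is stable, whatever its mass. For \eqref{NLS}, such properties were known for the solutions of \cite{RS,HR}, whose profile is close to $Q$.

The classical virial bound $\int_0^T(T-s)\|\na u\|_{L^2}^2ds<\infty$ allows rates within a logarithm of $(T-t)^{-1}$. For powers $7/3<p<5$, Merle, Rapha\"el and Szeftel \cite{MRS} found the fastest radial rate, in the same averaged sense as in (1). It is $(T-t)^{-1/(1+\alpha)}$ with $\alpha=\frac{5-p}{2(p-1)}$, and its exponent tends to $1$ as $p\to5$. Part (1) shows that at $p=5$ the exponent drops to at most $7/8$. This is a consequence of the following inequality.

\begin{thm}\label{Thm:Mor}
Let $u$ be a radial $H^1$ solution on $[t_0-2\tau,t_0+2\tau]$, with mass $M$ and energy $E$, where $0<\tau\le M$. Then, with an absolute constant $C$,
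\begin{equation}\label{Mor}
 \frac1\tau\int_{t_0-\tau}^{t_0+\tau}\int_{\R^3}\frac{|u|^6}{1+(M\tau)^{-1/4}|x|}\,dx\,dt\le C\Big(\max(E,0)+(M/\tau)^{3/2}\Big).
\end{equation}
\end{thm}

The two sides are comparable when the mass fills a ball of radius $(M\tau)^{1/4}$ evenly and the energy is negligible. Formally, this is what happens in the quintic analogue of the quasi-classical collapse of Zakharov and Kuznetsov \cite{ZK}.

\begin{rem}
These results fall short of the soliton resolution conjecture. We do not show that the core consists of ground states, and we do not exclude that the core of a global solution is unbounded on a sparse set of times. We also do not claim that the exponent $7/8$ is optimal, or that $m_n$ is an integer multiple of $\|Q\|_{L^2}^2$.
\end{rem}

We next outline the proofs. The function $ru$ solves a quintic equation on the half-line with coefficient $r^{-4}$, so the problem is mass-critical away from the origin. For large data, the error made in cutting off the virial identity is therefore as large as the main term. In two places we overcome this by letting the weight depend on the solution.

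For Theorem \ref{Thm:Main}, the only information available is a bound on the time average of the kinetic energy. We show that this already gives subcritical bounds and strong local compactness away from the origin. The free wave is then extracted by testing against incoming and outgoing waves, as in \cite{En,T04}. Inside the core, the danger is that energy is spread thinly over many scales. We view the $(t,r)$ half-plane as a hyperbolic plane and use a virial weight which depends on the hyperbolic distance to the set where the solution is not small. This shows that almost all the energy stays within a bounded distance of that set.

For Theorem \ref{Thm:Mor}, the weight is a positive sawtooth. Its slope is one almost everywhere, so the terms of indefinite sign combine into the conserved energy, except at the teeth. At each time we place the teeth by a minimization. Minimality keeps the mass near the teeth small, and there the inequality of Ogawa and Tsutsumi \cite{OT} applies. The freedom to move the teeth also yields the square of the radial momentum with a good sign, which absorbs the boundary terms in time. Other multipliers adapted to the mass density have been used recently in \cite{SZ,Y}.

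\section{Notation}
We write $X\lesssim Y$ for $X\le CY$. Fix a smooth non-increasing function $\phi$ on $[0,\infty)$ with $\phi=1$ on $[0,1]$ and $\phi=0$ on $[2,\infty)$. Put $\phi_R(r):=\phi(r/R)$ and $A_R:=[R/2,2R]$. An integral without limits or differential is taken in $r$ over $(0,\infty)$.

We identify $u$ with $w:=ru$, extended as an odd function of $r\in\R$. Free waves become solutions of $iw_t+w_{rr}=0$, and \eqref{NLS} becomes
\begin{equation}\label{eqw}
 iw_t+w_{rr}+N=0,\qquad N:=r^{-4}|w|^4w .
\end{equation}
\emph{Rescaling by $\la$} means replacing $w$ with $\la^{-1/2}w(\la^2t,\la r)$. Define
\begin{gather*}
 \rho:=|w|^2,\qquad j:=\Im(\bar ww_r),\qquad q:=r^{-4}\rho^3,\qquad e:=|w_r|^2+r^{-2}\rho,\\
 k:=\|w\|^2:=\int|w_r|^2,\qquad p:=\int q,\qquad \cE:=k-p/3,\qquad m(t,R):=\int\phi_R^2\rho .
\end{gather*}
Then $\|\na u\|_{L^2}^2=4\pi k$, $\|u\|_{L^6}^6=4\pi p$ and $E=2\pi\cE$. Hardy's inequality gives $\int e\le5k$. Hence $m\lesssim R^2k$, and for fixed $t$ we have $m(t,R)=o(R^2)$ both as $R\to0$ and as $R\to\infty$.

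The mass and virial identities take the form
\begin{gather}
 \frac d{dt}\int\psi\rho=2\int\psi'j,\qquad\Big|\frac d{dt}\|\chi w\|_{L^2}\Big|\le2\|\chi'w_r\|_{L^2},\label{mass}\\
 \frac d{dt}\int aj=\cV[a]:=\int\Big(2a'|w_r|^2-\frac12a'''\rho-\frac23a'q-\frac43\,\frac ar\,q\Big).\label{vir}
\end{gather}
Here the weights are real and smooth, and $a$ is a constant multiple of $r$ near $r=0$. They have bounded support or, if the mass is finite, are bounded together with their derivatives.

Applying the fundamental theorem of calculus to $|w|^2$ and to $|w|^4$, we obtain
\begin{gather}
 \|w\|_{L^\infty(A_R)}^4\lesssim\int_{A_R}\rho\int_{A_R}e,\qquad \int_{A_R}q\lesssim\Big(R^{-2}\int_{A_R}\rho\Big)^2\int_{A_R}e,\label{GN}\\
 \|w/r\|_{L^\infty(A_R)}^4\lesssim R^{-2}\Big(k\int_{A_R}q\Big)^{1/2}.\label{GN2}
\end{gather}

Fix a smooth $\Psi\ge0$ with bounded support, such that $\Psi=r^2/2$ on $[0,1]$ and $\Psi''\le1$. Put $V_R:=R^2\int\Psi(r/R)\rho$. There is an absolute constant $\eta_0>0$ such that
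\begin{equation}\label{OT}
 \sup_{R'\ge R}\frac{m(t,R')}{R'^2}\le\eta_0\implies\int_R^\infty q\le k\quad\text{and}\quad V_R''\le12\cE+1-6k .
\end{equation}
Indeed, \eqref{GN} gives $\int_R^\infty q\lesssim\eta_0^2k$, while \eqref{vir} gives $V_R''\le4(k-p)+C\int_R^\infty q+C\eta_0$, and $k-p=3\cE-2k$.

We use the following known results.
\begin{enumerate}
\item[(A)] \cite{CW,CKSTT} Solutions belong to $L^4_tL^\infty_x$ on compact time intervals. If $u\in L^{10}([0,T_+)\times\R^3)$, then $u$ scatters.
\item[(B)] \cite{KM} If $E(u_0)\le E_0<E(W)$ and $\|\na u_0\|_{L^2}<\|\na W\|_{L^2}$, then $u$ is global and $\|u\|_{L^\infty_t\dot H^1\cap L^{10}_{t,x}}\le C(E_0)$.
\item[(C)] \cite[Theorem 2.14]{KM}, cf.~\cite{CKSTT}. For each $B>0$ there is $\nu>0$ with the following property. Let $\tilde u$ be a solution on $I\ni t_0$ with $\|\tilde u\|_{L^\infty_t\dot H^1\cap L^{10}_{t,x}}\le B$. If $g:=u(t_0)-\tilde u(t_0)$ satisfies $\|g\|_{\dot H^1}\le B$ and $\|e^{i(t-t_0)\Delta}g\|_{L^{10}(I\times\R^3)}\le\nu$, then $u\in L^{10}(I\times\R^3)$.
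\item[(D)] \cite{Do} If $\|Z_0\|_{L^2(\R)}^2\le m'<\|Q\|_{L^2(\R)}^2$, then the solution of $iZ_t+Z_{rr}+|Z|^4Z=0$ with data $Z_0$ is global. Its $L^6_{t,r}$ norm, and hence each of its Strichartz norms, is bounded in terms of $m'$.
\end{enumerate}

\section{Proof of the main theorem}
We deduce Theorem \ref{Thm:Main} from four propositions. The first, proved in Section \ref{Sec:Mean}, is the substitute for an a priori bound.

\begin{prop}[Mean kinetic energy]\label{Prop:Mean}
If $T_+=\infty$, then there is $\La<\infty$ such that $\int_0^tk\,ds\le\La t$ for all $t>0$.
\end{prop}

The second, proved in Section \ref{Sec:Local}, says what such a bound yields away from the origin.

\begin{prop}[Local compactness]\label{Prop:Local}
Let $\La>0$, and let $A\subset(0,\infty)$ be a compact interval.
\begin{enumerate}
\item If $w$ solves \eqref{eqw} on an interval $I$ with $0<|I|\le1$ and $\int_Ik\,dt\le\La|I|$, then $\sup_{t\in I}\|w(t)\|_{L^{12}(A)}\le C(\La,A)$.
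\item The solutions on $[-\frac12,\frac12]$ with $\int k\,dt\le\La$ form a precompact subset of $L^2([-\frac14,\frac14];H^1(A))$.
\end{enumerate}
\end{prop}

In case \eqref{typeII} we replace $u(t)$ with $\bar u(T_+-t)$. Then both cases of the theorem fit one setting: $w$ is a solution on an interval $\cD$, we study the limit $t\to t_*$, and
\begin{equation}\label{setting}
 (\cD,t_*)=([0,\infty),\infty)\ \text{ or }\ ((0,T_+],0),\qquad\int_0^tk\,ds\le\La t\quad(t\in\cD).
\end{equation}
The third proposition, proved in Section \ref{Sec:Rad}, produces the free wave.

\begin{prop}[Radiation]\label{Prop:Rad}
Assume \eqref{setting}. There is a free wave $w_L$ such that, for all $0<\ep<B<\infty$, as $t\to t_*$,
\begin{gather}
 \|(1-\phi_{\ep\sqrt t})w(t)-w_L(t)\|\to0,\label{rad1}\\
 \frac{m(t,B\sqrt t)}t+\int_{\ep\sqrt t}^{B\sqrt t}(e+q)(t)\,dr\to0.\label{rad2}
\end{gather}
\end{prop}

The fourth, proved in Section \ref{Sec:Core}, deals with all the scales below the parabolic one.

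\begin{prop}[Compactness of the core]\label{Prop:Core}
For all $\La,\ep>0$ there are $J\in\mathbb N$ and a compact set $\cK\subset\dot H^1\rad$ with the following property. If $w$ solves \eqref{eqw} on $[\frac12,3]$ and $\int_{1/2}^3(k+p)\,dt\le\La$, then $\dist(\phi_{1/4}w(t),\cK_J)\le\ep$ for all $t\in[1,2]$ outside a set of measure at most $\ep$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
By Proposition \ref{Prop:Mean} we are in the setting \eqref{setting}, and (1) follows from \eqref{rad1}.

Put $w_c:=\phi_{\sqrt t}w$, $k_c:=\|w_c\|^2$ and $\cE_c:=E_c/2\pi$. By \eqref{rad1} and \eqref{rad2},
\begin{equation}\label{wc}
 \|w-w_L-w_c\|\to0,\qquad \cE(w_c)=\cE(w)-\cE(w-w_c)+o(1)\to\cE_c .
\end{equation}
Let $S\to t_*$ and $a:=r\phi_{\sqrt S}$. For $t/S$ in a compact subset of $(0,\infty)$, \eqref{rad2} and \eqref{wc} give, uniformly,
\[
 \cV[a]=6\cE_c-4k_c+o(1),\qquad \Big|\int aj\Big|\lesssim\big(S\,m(t,2\sqrt S)\,k\big)^{1/2}=o(S)\sqrt k .
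\]
Multiply \eqref{vir} by $S^{-1}\chi(t/S)$ with $\chi\in C_c^\infty(0,\infty)$, and integrate by parts. Using \eqref{setting}, we get
\[
 \frac1S\int\chi(t/S)\Big(k_c-\frac32\cE_c\Big)dt\to0 .
\]
Since $0\le k_c\lesssim k$, \eqref{setting} allows us to replace $\chi$ with the indicator of $(0,1)$. With \eqref{wc}, this is the first claim of (2).

Suppose that $E_c<E(W)$, and return to the original direction of time. Let $u_c$ correspond to $w_c$. There are times $t_n\to T_+$ with
\[
 E(u_c(t_n))\to E_c,\qquad\limsup_{n\to\infty}\|\na u_c(t_n)\|_{L^2}^2\le3E_c<\|\na W\|_{L^2}^2 .
\]
By (B), the solutions with data $u_c(t_n)$ obey uniform bounds. We have $u(t_n)-u_c(t_n)=u_L(t_n)+o(1)$ in $\dot H^1$, and $\|u_L\|_{L^{10}([t_n,T_+)\times\R^3)}\to0$. So $u$ scatters, by (C) and (A). If $u$ scatters, then $u_c\to0$ by the local decay of free waves (see Step 4 in Section \ref{Sec:Rad}), so $E_c=0$. This proves (2).

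For (3), rescale by $\sqrt S$ and apply Proposition \ref{Prop:Core}. Its hypothesis follows from \eqref{setting} and $p=3(k-\cE)$. By \eqref{rad2} and \eqref{wc}, $\|w-w_L-\phi_{\sqrt S/4}w\|\to0$ uniformly on $[S,2S]$. Summing over $S=2^{-n}t$, $n\ge1$, gives (3). If $T_+=\infty$, then $\cE=\cE_c+\|w_L\|^2$ with both terms non-negative. So (2) shows that the hypothesis of Proposition \ref{Prop:Core} holds with $\La=C(\cE+1)$ for large $S$, which gives the last assertion.
\end{proof}

\section{Mean kinetic energy}\label{Sec:Mean}
Here we prove Proposition \ref{Prop:Mean}. The argument couples the virial inequality with a scale-invariant local mass, an idea of Merle and Rapha\"el \cite{MR08} which is also used in \cite{MMYZZ}.

Put $\Gamma(t):=\int_0^t(t-s)k\,ds$ and $R:=L\sqrt S$, where $L$ is a large constant and $S$ is large depending on $L$. The function
\[
 X(t):=\sup_{R'\ge R}R'^{-2}m(t,R')
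\]
is continuous. As $S\to\infty$, we have $X(0)=o(1)$ and $V_R(0)+S|V_R'(0)|=o(S^2)$.

Suppose that $X\le\eta_0$ on $[0,t]$ for some $t\le S$. Integrating \eqref{OT} twice and using $V_R\ge0$, we get
\begin{equation}\label{Gam}
 \Gamma(t)\le(|\cE|+1)S^2 .
\end{equation}
For $R'\ge R$, \eqref{mass}, \eqref{vir} and \eqref{OT} give $|\p_tm(\cdot,R')|\lesssim k$ and $|\p_t^2m(\cdot,R')|\lesssim R'^{-2}k$ on $[0,t]$. By Taylor's formula,
\[
 X(t)\le X(0)+Ck(0)L^{-2}+C(|\cE|+1)L^{-4}\le\eta_0/2 .
\]
By continuity, $X\le\eta_0$ on $[0,S]$, so \eqref{Gam} holds at $t=S$. Hence $\int_0^{S/2}k\,dt\le2(|\cE|+1)S$ for all large $S$. Since $k$ is continuous, the proposition follows. \qed

\section{Local compactness}\label{Sec:Local}
This section contains the proof of Proposition \ref{Prop:Local}. Constants may depend on $\La$ and on the compact intervals involved.

\subsection{A subcritical bound}
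At some time in $I$ we have $k\le\La$. By \eqref{mass}, $w$ is therefore bounded in $L^2$ on bounded sets of $r$, uniformly on $I$. Then \eqref{GN} gives $|w|^4\lesssim k$ on compact subsets of $(0,\infty)$.

Take $\chi\in C_c^\infty(0,\infty)$ equal to $1$ on $A$. For small $h\ne0$, put $D:=w(t,r+h)-w(t,r)$. On the support of $\chi$ we have $|iD_t+D_{rr}|\lesssim k(|D|+|h||w|)$, whence
\begin{equation}\label{diffq}
 \Big|\frac d{dt}\|\chi D\|_{L^2}\Big|\lesssim\sqrt k+k\big(\|\chi D\|_{L^2}+|h|\big).
\end{equation}
Given $t\in I$, choose an interval $I'\subset I$ of length $\min(|h|,|I|)$ containing $t$. It contains a time at which $k\le\La/|h|$, and at that time $\|\chi D\|_{L^2}\lesssim|h|^{1/2}$. Moreover $\int_{I'}\sqrt k\,dt\le(\La|h|)^{1/2}$. So Gronwall's inequality applied to \eqref{diffq} gives $\|\chi D(t)\|_{L^2}\lesssim|h|^{1/2}$. Thus $\chi w(t)$ is bounded in $B^{1/2}_{2,\infty}(\R)\subset H^{5/12}(\R)\subset L^{12}(\R)$, which is (1).

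\subsection{Strong convergence of the gradient}
Let $w_n$ be a sequence of solutions as in (2). Locally in $r>0$, $w_n$ is bounded in $L^2_tH^1\cap L^\infty_tL^{12}$, and $\p_tw_n$ is bounded in $L^2_tH^{-1}$. By the Aubin--Lions lemma, a subsequence converges in $L^2_{t,r}$, hence in $L^{10}_{t,r}$, locally in $r>0$. Put $d:=w_n-w_{n'}$ and $G:=id_t+d_{rr}$. Then $d$ and $G$ tend to $0$ in $L^2_{t,r}$, locally in $r>0$, as $n,n'\to\infty$.

For $\ep>0$, choose $a\in C_c^\infty(0,\infty)$ with $a'\ge1$ on $A$ and $a'\ge-\ep$ everywhere. We have
\[
 \frac d{dt}\int a\Im(\bar dd_r)=\int\Big(2a'|d_r|^2-\frac12a'''|d|^2+\Re\big[\bar G(2ad_r+a'd)\big]\Big).
\]
Multiply by $\phi(4|t|)$ and integrate in time. Since $d_r$ is bounded in $L^2_{t,r}$, we find that $\iint\phi(4|t|)a'|d_r|^2\,dr\,dt\to0$. Consequently
\[
 \limsup_{n,n'\to\infty}\int_{-1/4}^{1/4}\int_A|d_r|^2\,dr\,dt\le4\ep\La .
\]
As $\ep$ is arbitrary, (2) follows. \qed

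\section{Radiation}\label{Sec:Rad}
We now prove Proposition \ref{Prop:Rad}. Constants may depend on $\La$ and $\ep$. We write $\LR{\cdot,\cdot}$ for the inner product of $L^2(\R)$, and $\hat s:=\max(s,1)$.

By \eqref{setting}, there are times $t_n\to t_*$ with $k(t_n)\le2\La$. After passing to a subsequence, there is a free wave $w_L$ such that $y:=\p_r(w-w_L)$ satisfies
\begin{equation}\label{weak}
 e^{-it_n\p_r^2}y(t_n)\rightharpoonup0\quad\text{in }L^2(\R).
\end{equation}
If $t_*=0$, then $w(t_n)\to w_L(0)$ locally uniformly, and we define $m(0,R)$ using $w_L(0)$. In both cases, \eqref{mass} and \eqref{setting} yield
\begin{equation}\label{flux}
 m(s,R)^{1/2}\le m(0,R)^{1/2}+Cs/R .
\end{equation}

From now on we rescale $w$ and $w_L$ by $\sqrt t$, keep the same letters, and call the new time $s\in\cD/t$. The bounds \eqref{setting} and \eqref{flux} are unchanged. The symbol $o(1)$ refers to the limit $t\to t_*$, and the claims to be proved concern $s=1$.

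\subsection*{Step 1: Local mass}
For each fixed $R$ we have $m(0,R)=o(1)$. Since $m$ is non-decreasing in $R$, and $R$ may be taken arbitrarily large in \eqref{flux},
\begin{equation}\label{small}
 \sup_{s\le B}m(s,B)=o(1)\ \text{ for every }B,\qquad m(s,R)\lesssim R^2\ \text{ for }R\ge\ep\hat s .
\end{equation}
Put $\mu(s):=\int_\R|w(s,r)|(\hat s+|r|)^{-5}dr$. By \eqref{small}, $\mu(s)\lesssim\hat s^{-7/2}$, and $\mu=o(1)$ uniformly for bounded $s$. Hence
\begin{equation}\label{mu}
 \sup_s\mu(s)+\int\mu(s)\,ds=o(1).
\end{equation}

\subsection*{Step 2: The nonlinear term}
Let $\chi(s,r):=1-\phi(r/(\ep\hat s))$ for $r\ge0$, and $\chi:=0$ for $r<0$. For $s>0$ and $R\ge\ep\hat s$, the mean of $k$ over $[s-\min(R^2,s/2),s]$ is at most $\La\max(2,\ep^{-2})$. Rescaling by $R$, we may apply Proposition \ref{Prop:Local}(1). Interpolation between $L^2$ and $L^{12}$ then gives
\[
 \int_{A_R}q(s)\lesssim\big(R^{-2}m(s,2R)\big)^{3/5}.
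\]
Since $|(\chi N)_r|\lesssim|w/r|^4e^{1/2}$, \eqref{GN2} implies
\[
 \|(\chi N)_r(s)\|_{L^2}\lesssim k(s)\sup_{R\ge\ep\hat s}R^{-2}\big(R^{-2}m(s,2R)\big)^{3/10}.
\]
By \eqref{small}, the supremum is $O(\hat s^{-2})$, and it is $o(1)$ uniformly in $s$. By \eqref{setting}, $\int_{s\ge B}ks^{-2}ds\lesssim1/B$. Therefore
\begin{equation}\label{nonl}
 \int\|(\chi N)_r\|_{L^2}\,ds=o(1).
\end{equation}

\subsection*{Step 3: Incoming and outgoing test functions}
Let $\fy\in C_c^\infty(20\ep,\infty)$ with $\|\fy\|_{L^2}=1$. Let $P_+$ be a Fourier multiplier with a smooth symbol, equal to $0$ for $\xi\le2\ep$ and to $1$ for $\xi\ge4\ep$. Put $P_-:=1-P_+$ and $\fy_\pm(s):=e^{i(s-1)\p_r^2}P_\pm\fy$. We claim that, uniformly in $\fy$,
\begin{equation}\label{nonst}
 |\p_r^l\fy_\pm(s,r)|\lesssim(\hat s+|r|)^{-5}\qquad(l\le2,\ r\le2\ep\hat s),
\end{equation}
for $s\ge1$ in the case $+$, and for $0\le s\le1$ in the case $-$.

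The kernel from $r'\ge20\ep$ to $r$ is an oscillatory integral with phase $\Phi(\xi)=(r-r')\xi-(s-1)\xi^2$. In the first case $r\le2\ep+(s-1)\xi$ on the support of the symbol. In the second case $r\le2\ep$ and $2(1-s)\xi\le8\ep$. So in both cases
\[
 |\Phi'|\gtrsim r'+|r|+\hat s+|s-1||\xi|,\qquad|\Phi''|\lesssim|\Phi'|/(1+|\xi|).
\]
Each integration by parts in $\xi$ thus gains a factor $(1+|\xi|)^{-1}(r'+|r|+\hat s)^{-1}$. The Cauchy--Schwarz inequality in $r'$ gives \eqref{nonst}.

The function $z:=(\chi w)_r$ satisfies, on $\R$,
\[
 iz_s+z_{rr}=-(\chi N)_r+\big((i\chi_s-\chi_{rr})w\big)_r+2(\chi_rw)_{rr}.
\]
Integrating by parts and using \eqref{nonst}, we obtain, in the respective ranges of $s$,
\[
 \Big|\frac d{ds}\LR{z,\fy_\pm}\Big|\lesssim\|(\chi N)_r\|_{L^2}+\mu,\qquad|\LR{z-w_r,\fy_\pm}|\lesssim\mu .
\]
The products $\LR{\p_rw_L,\fy_\pm}$ are constant in $s$. Hence \eqref{mu} and \eqref{nonl} give
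\begin{equation}\label{twopt}
 \LR{y(1),\fy}=\LR{y(s_+),\fy_+(s_+)}+\LR{y(s_-),\fy_-(s_-)}+o(1),
\end{equation}
uniformly in $\fy$ and in $s_\pm\in\cD/t$ with $s_-\le1\le s_+$.

\subsection*{Step 4: Conclusion}
Suppose that $t_*=\infty$. Take $s_+=t_n/t$ and let $n\to\infty$. The first term of \eqref{twopt} disappears, by \eqref{weak}. Take $s_-=0$. As $t\to\infty$, $y(0)$ is a fixed $L^2$ function which is being concentrated at the origin. So it tends to $0$ in $L^2(|r|\ge2\ep)$ and in $L^1(|r|\le2\ep)$. By \eqref{nonst}, the second term is $o(1)$.

Suppose that $t_*=0$. Take $s_-=t_n/t$ and let $n\to\infty$, which removes the second term. Take $s_+=T_+/t$. In the original variables, the first term pairs the fixed function $y(T_+)\in L^2$ with a function which is bounded in $L^2$ and has frequencies $\xi\ge2\ep/\sqrt t$. So it is $o(1)$.

In both cases $y(1)\to0$ in $L^2(20\ep,\infty)$, for every $\ep>0$. We also have $\p_rw_L(1)\to0$ in $L^2(0,B)$ for every $B$. If $t_*=0$, this follows from the continuity of the free flow in $L^2$. If $t_*=\infty$, it follows from the $L^1\to L^\infty$ decay estimate and density. Thus $w_r(1)\to0$ in $L^2(\ep,B)$, which with \eqref{small} and \eqref{GN} gives \eqref{rad2}. Finally, \eqref{rad1} follows from the identity
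\[
 \p_r\big((1-\phi_\ep)w-w_L\big)=(1-\phi_\ep)y-\phi_\ep\p_rw_L-\phi_\ep'w
\]
at $s=1$. \qed

\section{Compactness of the core}\label{Sec:Core}
This section is devoted to Proposition \ref{Prop:Core}. We extend $e$ and $k$ by zero for $t\notin[\frac12,3]$.

\subsection{The active set}
For $\la\ge4$, put
\[
 e_\la(t,r):=r^{-2}\int_{|s-t|\le\la r^2}\int_{r/\la}^{\la r}e(s,r')\,dr'\,ds .
\]
Let $\eta>0$ be a small absolute constant and let $L\ge4$. Define
\[
 \cA:=\{(t,r)\in\R\times(0,\infty)\mid e_4(t,r)\ge\eta\ \text{ or }\ r\ge1/L\}.
\]
Let $(t,r)\notin\cA$ with $t\in[\frac34,\frac52]$. Take a cut-off $\chi$ at scale $r$, equal to $1$ on $A_r$ and supported in $[r/4,4r]$. On the interval $|s-t|\le4r^2$, the mean of $\|\chi w\|_{L^2}$ is $O(\sqrt\eta\,r)$. So is its oscillation, by \eqref{mass}. Hence $\int_{A_r}\rho(t)\lesssim\eta r^2$, and \eqref{GN} gives
\begin{equation}\label{quiet}
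 \int_{A_r}q(t)\lesssim\eta^2\int_{A_r}e(t).
\end{equation}

Equip the half-plane with the hyperbolic metric $r^{-4}dt^2+r^{-2}dr^2$. Its closed balls are compact, and the maps $(t,r)\mapsto(t_0+\la^2t,\la r)$ are isometries. Let $\vartheta$ be a smooth probability density supported in the unit ball about $(0,1)$, and put
\begin{align*}
 \Om_0&:=\min\big(1,L^{-1}(\dist(\cdot,\cA)-1)_+\big),\\
 \Om(t,r)&:=\iint\Om_0(t+r^2s,rr')\,\vartheta(s,r')\,ds\,dr' .
\end{align*}
Then $0\le\Om\le1$, $\Om=0$ on $\cA$, and $\Om=1$ at distance at least $L+2$ from $\cA$. Since $\Om_0$ is $L^{-1}$-Lipschitz, letting the derivatives fall on $\vartheta$ gives
\begin{equation}\label{slow}
 |r^2\p_t\Om|+\sum_{l=1}^3|r^l\p_r^l\Om|\lesssim1/L .
\end{equation}
The set $u([\frac12,3])$ is compact in $\dot H^1$, so $e_4\to0$ uniformly as $r\to0$. Therefore $\Om=1$ for small $r$.

\subsection{Energy far from the active set}
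Apply \eqref{vir} with $a=r\Om$, adding the term $\int a_tj$. By \eqref{slow} and $|j|\le re$,
\[
 \frac d{dt}\int r\Om j=2\int\Om(|w_r|^2-q)+O\Big(\frac{k+p}L\Big),\qquad\Big|\int r\Om j\Big|\lesssim\frac k{L^2}.
\]
The identity $\int r^{-2}\Om\rho=\int r^{-1}(\Om\rho)_r$ gives
\[
 \int\Om e\le5\int\Om|w_r|^2+Ck/L .
\]
Integrating \eqref{quiet} against $\Om\,dr/r$ and using \eqref{slow}, we get for $t\in[\frac34,\frac52]$
\[
 \int\Om q\le C\eta^2\int\Om e+C(k+p)/L .
\]
Thus $\frac d{dt}\int r\Om j\ge\frac15\int\Om e-C(k+p)/L$, once $\eta$ is fixed small enough. Integration against a cut-off in time yields
\begin{equation}\label{far}
 \int_1^2\int\Om e\,dr\,dt\lesssim\La/L .
\end{equation}

\subsection{Counting the remaining scales}
Let $R$ range over the dyadic numbers $\le1/4$. Put $\theta:=\phi-\phi_{1/2}$, so that $\phi_{1/4}=\sum_R\theta(r/R)$. For $t\in[1,2]$, let $\cR(t)$ be the set of $R$ such that $\Om(t,\cdot)\not\equiv1$ on $A_R$. Since the supports have bounded overlap,
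\begin{equation}\label{rest}
 \Big\|\sum_{R\notin\cR(t)}\theta(r/R)w(t)\Big\|^2\lesssim\int\Om e .
\end{equation}

Let $S_R$ be the $R^2$-neighborhood of $\{t\in[1,2]\mid R\in\cR(t)\}$. If $t\in S_R$, then $(t,R)$ is within distance $L+4$ of $\cA$. Hence, for some $\la=\la(L)$, either $R\ge1/\la$ or $e_\la(t,R)\ge1/\la$. By Fubini's theorem,
\begin{equation}\label{count}
 \int_1^2\#\cR(t)\,dt\le\sum_R|S_R|\le C\log\la+\la\sum_R\int_\R e_\la(t,R)\,dt\le C_1,
\end{equation}
where $C_1$ depends only on $L$ and $\La$.

\subsection{Approximation at each scale}
Let $G$ be the set of $t\in[1,2]$ at which the Hardy--Littlewood maximal function of $k$ is at most $\La_1:=C\La/\ep$. For a suitable $C$, we have $|[1,2]\setminus G|\le\ep/3$. Put
\[
 g_R(t,r):=\theta(r)R^{-1/2}w(t,Rr)\in H^1_0(A_1).
\]
Then $\|g_R(t)\|^2\le C\La_1$ for $t\in G$. Let $\ep_1>0$. By Proposition \ref{Prop:Local}(2), rescaled, there is an orthogonal projection $\Pi$ of finite rank in $H_0^1(A_1)$, depending only on $\La_1$ and $\ep_1$, such that
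\[
 \int_{|s-t|\le R^2/4}\|(1-\Pi)g_R(s)\|^2ds\le\ep_1R^2\qquad(t\in G).
\]
A maximal $R^2/4$-separated subset of $\{t\in G\mid R\in\cR(t)\}$ has at most $4R^{-2}|S_R|$ points. Summing over these points and over $R$, we get
\begin{equation}\label{high}
 \int_G\sum_{R\in\cR(t)}\|(1-\Pi)g_R(t)\|^2dt\le4\ep_1C_1 .
\end{equation}

Let $\cK$ be the closed ball of radius $(C\La_1)^{1/2}$ in the range of $\Pi$. It is compact and contains $0$. By \eqref{far}, \eqref{rest} and \eqref{high},
\[
 \int_G\Big\|\phi_{1/4}w(t)-\sum_{R\in\cR(t)}R^{1/2}(\Pi g_R(t))(r/R)\Big\|^2dt\lesssim\La/L+\ep_1C_1 .
\]
Choose $L$, and then $\ep_1$, so that the left side is at most $\ep^3/3$. Take $J\ge3C_1/\ep$. Chebyshev's inequality, applied to this bound and to \eqref{count}, completes the proof. \qed

\section{The Morawetz inequality}\label{Sec:Mor}
We turn to Theorem \ref{Thm:Mor}. After a time translation and a rescaling by $(M\tau)^{1/4}$, we may assume that $t_0=0$, $M\ge1$ and $\tau=1/M$. Note that $\int\rho\le M$. We have to show that
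\begin{equation}\label{goal}
 \int_{-\tau}^\tau\int\frac q{1+r}\,dr\,dt\lesssim\tau\big(\max(\cE,0)+M^3\big).
\end{equation}

\subsection{A family of sawtooth weights}
Fix a smooth function $\zeta$ with $\zeta=0$ on $[0,1]$, $\zeta=1$ on $[3,\infty)$ and $0\le\zeta'\le3/4$. Put $Z(r):=\int_0^r\zeta$. Fix an even function $0\le\gamma\in C_c^\infty(-1,1)$ with $\int_\R\gamma^2=1$, and put
\[
 \om:=\frac1{720M},\qquad\beta(x):=\om^{-1}\gamma(x/\om)^2,\qquad H(x):=\int_{-\infty}^x\beta .
\]
For $y\in[0,1]$, define
\begin{gather*}
 a_y(r):=r-y\zeta(r)-\sum_{n\ge4}H(r-y-n),\\
 b_y(r):=\sum_{n\ge4}\beta(r-y-n),\qquad\psi_y(r):=\int_0^ra_y .
\end{gather*}
Then
\begin{equation}\label{deriv}
 a_y'=1-y\zeta'-b_y,\qquad\p_ya_y=b_y-\zeta,\qquad\p_y^2\psi_y=-b_y .
\end{equation}

For $r\le3$ we have $a_y=r-y\zeta\ge r/2$. For $r\ge3$ we have $a_y(r)=(\beta*\sigma)(r-y)$, where $\sigma(x)=x$ for $x<4$ and $\sigma(x)=3+x-\lfloor x\rfloor$ for $x\ge3$. So $2\le a_y\le4$ for $r\ge3$, and $a_y$ is $1$-periodic with mean $7/2$ for $r\ge5$. Moreover $\p_y\psi_y=r-y\zeta-a_y-Z$. These facts imply
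\begin{equation}\label{wts}
 \frac{2a_y}r-y\zeta'\ge\frac1{4(1+r)},\qquad\Big|\psi_y-\frac72Z\Big|\lesssim1,\qquad|\p_y\psi_y|\le4 .
\end{equation}
Insert \eqref{deriv} and the first bound of \eqref{wts} into \eqref{vir}. The constant term of $a_y'$ produces the energy, and we obtain
\begin{equation}\label{Va}
 \cV[a_y]\le2\cE+CM-\frac16\int\frac q{1+r}+\int\Big(-2b_y|w_r|^2+\frac12b_y''\rho+\frac23b_yq\Big).
\end{equation}

\subsection{Placing the teeth}
Let $f(t):=2\int_0^t\int\zeta j\,dr\,ds$, and put
\begin{align*}
 F(t,y)&:=\int\Big(\psi_y-\frac72Z\Big)\rho+\frac72f(t)+20M\Big(y-\frac12\Big)^2,\\
 Y(t)&:=\min_{0\le y\le1}F(t,y).
\end{align*}
The function $F$ is $C^2$, with $F_t=2\int a_yj$ and
\begin{equation}\label{Hess}
 F_{tt}=2\cV[a_y],\qquad F_{ty}=2\int b_yj-f',\qquad F_{yy}=40M-\int b_y\rho .
\end{equation}
The function $Y$ is continuous, and by \eqref{wts},
\begin{equation}\label{Yf}
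 Y=\tfrac72f+O(M).
\end{equation}

Fix $t$, let $y$ be a minimizer, and write $b:=b_y$. Comparing with $F(t,\frac12)$ and using $|\p_y\psi_y|\le4$, we find that $|y-\frac12|\le\frac15$. In particular $F_{yy}\ge0$, that is,
\begin{equation}\label{brho}
 \int b\rho\le40M .
\end{equation}
With $h:=3\om$, minimality also gives
\begin{align*}
 0&\le F(t,y+h)+F(t,y-h)-2F(t,y)\\
 &=40Mh^2-\int\rho\int_{-h}^h(h-|s|)\,b_{y+s}\,ds\,dr .
\end{align*}
The inner integral is at least $\om$ on the set $U:=\bigcup_{n\ge4}[y+n-\om,y+n+\om]$, which contains the support of $b$. Hence the mass near the teeth is small:
\begin{equation}\label{teeth}
 \int_U\rho\le360M\om=\frac12 .
\end{equation}

Since $|(\sqrt b)'|\lesssim M^{3/2}$, \eqref{teeth} implies
\[
 \|\sqrt b\,\rho\|_{L^\infty}\le\frac12\int|(\sqrt b\,\rho)_r|\le\Big(\frac12\int b|w_r|^2\Big)^{1/2}+CM^{3/2}.
\]
As $q\le\rho^3$ on $U$, it follows that
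\[
 \int bq\le\frac12\|\sqrt b\,\rho\|_{L^\infty}^2\le\frac12\int b|w_r|^2+CM^3 .
\]
Also $\int|b''|\rho\lesssim M^3$ by \eqref{teeth}. So at the minimizer, \eqref{Va} becomes
\begin{equation}\label{Vb}
 \cV[a_y]\le2\cE+CM^3-\frac16\int\frac q{1+r}-\int b|w_r|^2 .
\end{equation}

\subsection{Moving the teeth}
For any $c\in\R$ and small $|s|$ we have $Y(t+s)\le F(t+s,y+cs)$, with equality at $s=0$. By \eqref{Hess}, the second derivative of the right side at $s=0$ is at most
\[
 2\cV[a_y]+4c\int bj-2cf'+40Mc^2 .
\]
By \eqref{brho}, $4|c\int bj|\le2\int b|w_r|^2+80Mc^2$. Choosing $c=f'(t)/(120M)$ and using \eqref{Vb}, we obtain
\[
 \limsup_{s\to0}\frac{Y(t+s)+Y(t-s)-2Y(t)}{s^2}\le4\cE+CM^3-\frac13\int\frac q{1+r}-\frac{f'^2}{120M}.
\]
The right side is continuous in $t$. By Schwarz's criterion for concavity, it is therefore an upper bound for $Y''$ in the sense of distributions.

Test this bound against $\chi^2$, where $\chi(t):=\phi(|t|/\tau)$. By \eqref{Yf},
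\[
 \int Y(\chi^2)''dt\ge-7\int|f'\chi\chi'|\,dt-\frac{CM}\tau\ge-\int\frac{\chi^2f'^2}{120M}\,dt-\frac{CM}\tau .
\]
The terms containing $f'^2$ cancel. Since $M/\tau=\tau M^3$, we arrive at \eqref{goal}. \qed

\section{Regularity away from the origin}\label{Sec:Reg}
The following criterion links the blow-up rate to the singular set.

\begin{prop}[Regularity criterion]\label{Prop:Reg}
Let $w$ be a solution of finite mass on $[0,T)$, where $T<\infty$ and $\int_0^T\sqrt k\,dt<\infty$. Then $\rho(t)\,dr$ converges weakly to a finite measure $\mu$ on $[0,\infty)$ as $t\to T$. Moreover, $w\in L^4((0,T);L^\infty(U))$ for some neighborhood $U$ of $r=\infty$. The same holds for some neighborhood of each $r_0>0$ such that $\mu(\{r_0\})<\|Q\|_{L^2}^2r_0^2$.
\end{prop}

The convergence follows from \eqref{mass}. We prove the rest in two steps.

\subsection{Small mass}
We claim that there is an absolute constant $\eta_1>0$ with the following property. If $0<R_1<R_2\le\infty$ and $\int_{R_1}^{R_2}\rho\le\eta_1R_1^2$ on some interval $[t_0,T)$, then $w\in L^4((t_0,T);L^\infty(R_1+h,R_2-h))$ for all small $h>0$.

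By rescaling we may take $R_1=1$. For $t_1\in(t_0,T)$, put
\[
 X(h):=\int_{t_0}^{t_1}\|w\|_{L^\infty(1+h,R_2-h)}^4\,dt\le X(0)<\infty .
\]
Let $\chi$ be a cut-off equal to $1$ on $[1+h,R_2-h]$ and supported in $[1+h/2,R_2-h/2]$. Then $z:=\chi w$ satisfies
\[
 iz_t+z_{rr}=-r^{-4}|w|^4z+g,\qquad g:=2\chi'w_r+\chi''w,\qquad\|g\|_{L^1_tL^2}\le Bh^{-2},
\]
where $B$ is independent of $h$ and $t_1$.

Split $[t_0,t_1]$ into at most $1+X(h/2)$ intervals $I$, each of which contributes at most $1$ to $X(h/2)$. Since $\|z(t)\|_{L^2}^2\le\eta_1$ for all $t$, the one-dimensional Strichartz estimate gives
\[
 \|z\|_{L^4(I;L^\infty)}\lesssim\eta_1^{1/2}+\|g\|_{L^1(I;L^2)} .
\]
Summing the fourth powers, we get
\[
 X(h)\le C\eta_1^2\big(1+X(h/2)\big)+CB^4h^{-8}.
\]
Choose $\eta_1$ with $C\eta_1^2\le2^{-9}$ and iterate. This gives $X(h)\lesssim1+B^4h^{-8}$, uniformly in $t_1$, and proves the claim. Taking $R_1$ large and $R_2=\infty$ gives the assertion at infinity.

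\subsection{Mass below the ground state}
By rescaling we may take $r_0=1$. Choose $m'$ with $\mu(\{1\})<m'<\|Q\|_{L^2}^2$. Since $\mu$ is finite, the claim applies near every point of a punctured neighborhood of $1$.

Let $0\le\chi\le1$ be a cut-off equal to $1$ near $r=1$ and supported in $|r-1|\le h$. If $h$ is small, then $z:=\chi w$ satisfies $\|z(t)\|_{L^2}^2\le m'$ for $t$ close to $T$, and
\begin{gather*}
 iz_t+z_{rr}+|z|^4z=(1-r^{-4})|z|^4z+g,\\
 g:=2\chi'w_r+\chi''w+r^{-4}(\chi^4-1)|w|^4z\in L^1((0,T);L^2).
\end{gather*}
Let $Z$ be the solution in (D) with $Z(t_0)=z(t_0)$. Its norm in $\mathcal X:=L^5_tL^{10}_r$ is at most $C(m')$. For $d:=z-Z$, on any subinterval of $[t_0,T)$,
\[
 \|id_t+d_{rr}\|_{L^1_tL^2}\lesssim\big(\|Z\|_{\mathcal X}+\|d\|_{\mathcal X}\big)^4\|d\|_{\mathcal X}+h\big(\|Z\|_{\mathcal X}+\|d\|_{\mathcal X}\big)^5+\|g\|_{L^1_tL^2}.
\]

Divide $[t_0,T)$ into intervals on which $\|Z\|_{\mathcal X}$ is small. Their number depends only on $m'$. Choose $h$ small in terms of $m'$, and then $t_0$ so close to $T$ that $\|g\|_{L^1((t_0,T);L^2)}\le h$. The Strichartz estimate and a continuity argument on the successive intervals give $\|d\|_{\mathcal X}\le C(m')h$. Hence $iz_t+z_{rr}\in L^1_tL^2$ up to time $T$, and so $z\in L^4_tL^\infty$. \qed

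\section{Finite time blow-up}\label{Sec:Blow}
It remains to prove Theorem \ref{Thm:Blow}. Fix $R:=(M/\eta_0)^{1/2}$. Since $\int\rho=M/4\pi$, the hypothesis of \eqref{OT} holds at all times, for $u$ and for all solutions with nearby data.

\subsection{The rate}
By \eqref{OT} and $k=\cE+p/3$, we have $k\lesssim|\cE|+\int_0^Rq$. Apply Theorem \ref{Thm:Mor} with $t_0=T-3\tau$ and $\tau$ small. As $R(M\tau)^{-1/4}\sim(M/\tau)^{1/4}$, we obtain
\[
 \frac1\tau\int_{T-4\tau}^{T-2\tau}k\,dt\lesssim(M/\tau)^{7/4}.
\]
Summation over dyadic $\tau$ gives the first bound in (1). The second follows in the same way after the Cauchy--Schwarz inequality on each interval.

\subsection{The singular set}
By (1), Proposition \ref{Prop:Reg} applies. Thus $\Sigma$ is compact, and every singular radius $r_n>0$ satisfies $\mu(\{r_n\})\ge\|Q\|_{L^2}^2r_n^2$. In particular $\sum r_n^2<\infty$, so the radii can accumulate only at $0$.

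If $\Sigma$ were empty, then $u\in L^4((0,T);L^\infty(\R^3))$. Gronwall's inequality would bound $u$ in $\dot H^1$, so that $|u|^4u\in L^1_t\dot H^1$. The Strichartz estimate would give $u\in L^{10}_{t,x}$, contradicting (A).

Let $\chi$ be a smooth function on $\R^3$ which vanishes near $\Sigma$ and equals $1$ near infinity. Then $(i\p_t+\Delta)(\chi u)\in L^1((0,T);L^2)$, so $\chi u(t)$ converges in $L^2$ as $t\to T$. This defines $u^*$ outside the null set $\Sigma$, and $u^*\in L^2$ by Fatou's lemma. The measure $\mu$ equals $|ru^*|^2dr$ outside the countable set of singular radii. This gives (2), with $m_0=4\pi\mu(\{0\})$ and $m_n=r_n^{-2}\mu(\{r_n\})$.

\subsection{Stability}
Suppose first that $\int_0^Tk\,dt<\infty$. Since $\|w\|_{L^\infty}^4\lesssim Mk$, we have $\Sigma=\{0\}$. For $\delta>0$, H\"older's inequality gives $m(t,\delta)^3\lesssim\delta^6p$. Hence, by \eqref{mass},
\[
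 |\p_t\,m(t,\delta)^2|\lesssim\delta^{-1}m(t,\delta)^{3/2}\sqrt k\lesssim\delta^2\sqrt{pk}\lesssim\delta^2(k+|\cE|).
\]
So $\sup_tm(t,\delta)\to0$ as $\delta\to0$. With (2), this gives $u(t)\to u^*$ in $L^2(\R^3)$.

Suppose now that $\int_0^Tk\,dt=\infty$. By \eqref{OT}, there is $B$ such that $0\le V_R\le B$ and $V_R''\le B-6k$ for all solutions with data close to $u_0$ in $H^1\rad$. For $u$ itself, it follows that $V_R'(t)\to-\infty$ as $t\to T$.

Given $\delta\in(0,1)$, choose $t_1\in(T-\delta,T)$ with $V_R'(t_1)<-2B/\delta$. By continuous dependence, solutions with nearby data exist up to $t_1$ and satisfy the same inequality. If one of them existed at time $t_1+\delta$, it would have $V_R(t_1+\delta)\le B-2B+B/2<0$, which is impossible. So their blow-up times lie in $(T-\delta,T+\delta)$. \qed

\end{document}
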